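\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[left=2cm,right=2cm,top=2.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\veps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tM}{\widetilde M}
\newcommand{\hX}{\widehat X}
\newcommand{\DD}{\mathcal D}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Closed c-projectively flat manifolds]{Closed c-projectively flat manifolds\\ and K\"ahler metrics of index one}
\author{Claude}
\date{Autonomous unpublished manuscript}

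\begin{abstract}
A c-projective structure on a complex manifold is flat if its $J$-planar curves are locally those of the Fubini--Study metric. K\"ahler metrics of constant holomorphic sectional curvature, of any signature, give rise to such structures. The closed flat c-projective manifolds of complex dimension $n\geq2$ with holonomy in $PU(n,1)$ are determined: they are $\CP^n$, ball quotients and Hopf manifolds. By the same method, closed K\"ahler manifolds of index one with non-zero constant holomorphic sectional curvature are shown to be geodesically complete. They exist if and only if the curvature is negative and $n$ is odd.
\end{abstract}

\maketitle

\section{Introduction}

The $J$-planar curves of a K\"ahler metric form its c-projective structure; we refer to~\cite{CEMN} for the general theory. The symmetries of these structures are by now well understood. For K\"ahler surfaces with an essential c-projective vector field, the local symmetry algebras are computed in~\cite{MSV}. On closed K\"ahler manifolds of any dimension and signature, essential c-projective vector fields occur only on $\CP^n$~\cite{BMR}.

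The metrics of constant holomorphic sectional curvature (HSC) are set aside in the local classification. They all have the same local c-projective structure, the flat one, with the maximal symmetry algebra $\mathfrak{sl}(n+1,\CC)$. The problem that remains for them is global: which closed manifolds carry such a structure, and how do they lie over the model? For a definite metric on the whole manifold, the Hopf--Rinow theorem gives the answer. It gives no answer in two natural situations, which we illustrate by examples.

First, the metric may blow up along a hypersurface across which the flat structure extends. For instance, take the tori
\begin{equation}\label{eqn:tori}
	\CC/(\mathbb Z\log2+2\pi ik\,\mathbb Z)\,,\qquad k=1,2,\dots,
\end{equation}
with the projective coordinate $e^z$. They all have the holonomy group generated by $w\mapsto2w$, which preserves the hyperbolic metrics of the upper and lower half-planes. The $k$-th torus winds $k$ times around $\CC\setminus\{0\}$. By inserting annuli of this kind into a closed hyperbolic surface, one obtains infinitely many projective structures with the same holonomy in $PSL(2,\RR)\cong PU(1,1)$. Goldman~\cite{Goldman} showed that this operation, called grafting, produces all structures with Fuchsian holonomy.

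Second, the metric may be indefinite. Compactness then does not imply completeness, as is shown by the Clifton--Pohl torus, the quotient of
\begin{equation*}
	\Big(\RR^2\setminus\{0\}\,,\ \frac{dx\,dy}{x^2+y^2}\Big)
\end{equation*}
by a dilation. That closed Lorentzian manifolds of \emph{constant} curvature are nevertheless complete is a theorem of Carri\`ere~\cite{Carriere} in the flat case, and of Klingler~\cite{Klingler96} for non-zero curvature.

We treat both situations in complex dimension $n\geq2$. We prove that Goldman's grafting has no analogue there, and that Klingler's theorem does have one. The two statements have a common source, because the exterior of the ball in $\CP^n$ carries an indefinite K\"ahler metric of constant HSC.

\subsection{Preliminaries}

Throughout, manifolds are connected and of complex dimension $n\geq2$, and K\"ahler metrics may be indefinite. A K\"ahler metric has \emph{index one} if its associated Hermitian form has one negative and $n-1$ positive squares.

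\begin{definition}
A \emph{flat c-projective structure} on a complex manifold $M$ is an atlas with values in $\CP^n$ whose transition maps belong to $PGL(n+1,\CC)$.
\end{definition}

\noindent
Such a structure has a \emph{developing map} $\dev:\tM\to\CP^n$ on the universal cover. This is a local biholomorphism, equivariant under the \emph{holonomy} $\pi_1(M)\to PGL(n+1,\CC)$. We are concerned with holonomies that preserve a Hermitian form.

\begin{definition}
Let $\kappa\in\{\pm1\}$. On $V=\CC^{n+1}$, let $\la\cdot,\cdot\ra$ be the Hermitian product, linear in its first argument, with
\[
	Q(z)=\la z,z\ra=|z_0|^2+\kappa\big(-|z_1|^2+|z_2|^2+\dots+|z_n|^2\big)\,.
\]
We put $X=X_\kappa=\{[z]\in\CP^n: Q(z)>0\}$. For $Q(z)=1$ we identify $T_{[z]}X$ with $z^\perp$, and we equip it with the form $\kappa Q$.
\end{definition}

\noindent
The space $X$ is a simply connected, non-compact, geodesically complete K\"ahler manifold of index one with constant HSC $4\kappa$. For $\kappa=1$ we have $PU(Q)=PU(n,1)$, and $X$ is the exterior of the closure of the ball $B=\{Q<0\}$. For $\kappa=-1$ the form $Q$ has signature $(2,n-1)$.

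\begin{fact}[see \cite{BR}]\label{fct:model}
A K\"ahler manifold of index one with constant HSC $4\kappa$ is locally holomorphically isometric to $X_\kappa$. It therefore has a flat c-projective structure with holonomy in $PU(Q)$ and with $\dev(\tM)\subset X_\kappa$.
\end{fact}

\noindent
In general, if the holonomy lies in $PU(Q)$, then $M$ inherits K\"ahler metrics of constant HSC away from the real hypersurface that develops into $\{Q=0\}$. This is the flat case of the c-projective compactifications studied in~\cite{CG}.

\begin{example}\label{ex:hopf}
Let $\gamma\in PU(n,1)$ be loxodromic, with fixed null lines $[\ell]$ and $[\ell']$. In the affine chart $\CP^n\setminus\PP(\ell^\perp)\cong\CC^n$ with origin $[\ell']$, either $\gamma$ or $\gamma^{-1}$ is a linear contraction. The Hopf manifold $(\CC^n\setminus\{0\})/\la\gamma\ra$ has holonomy in $PU(n,1)$. It is the analogue of~\eqref{eqn:tori} with $k=1$.
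\end{example}

\begin{example}\label{ex:plane}
Let $\kappa=-1$ and $n\geq3$. Choose coordinates $(u,v,w)\in\CC^2\times\CC^{n-3}\times\CC^2$ in which $Q=2\Re(u\cdot\bar w)-|v|^2$. Let $U$ be the set of points for which $(u,v)\neq0$ and $[w]$ lies in the upper half-plane. Consider the group generated by $(u,v,w)\mapsto(2u,v,w/2)$ and by a torsion-free cocompact lattice of $SL(2,\RR)$, acting as $(A^{-T}u,v,Aw)$. The quotient of $U$ by this group is a bundle of Hopf manifolds over a closed Riemann surface. Its holonomy lies in $PU(Q)$ and preserves a totally isotropic plane.
\end{example}

\noindent
Our first theorem says that these examples show everything that can happen over $X$.

\begin{theorem}\label{thm:structure}
Let $M$ be a closed manifold with a flat c-projective structure whose holonomy lies in $PU(Q)$. Let $Y$ be a connected component of $\dev^{-1}(X)$. Then one of the following holds.
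\begin{enumerate}[label=(\roman*)]
	\item The developing map sends $Y$ biholomorphically onto $X$.
	\item It sends $Y$ biholomorphically onto $X\setminus\PP(\ell^\perp)$, for a null vector $\ell\neq0$.
	\item We have $\kappa=-1$ and $n\geq3$, and the holonomy of the stabiliser of $Y$ preserves a totally isotropic plane in $V$.
\end{enumerate}
\end{theorem}

\noindent
For $\kappa=1$ this leads to a complete classification.

\begin{theorem}\label{thm:ball}
Let $M$ be a closed manifold with a flat c-projective structure whose holonomy lies in $PU(n,1)$. Then the developing map is injective, and one of the following holds.
\begin{enumerate}[label=(\roman*)]
	\item $M=\CP^n$.
	\item The image of the developing map is $B$, and $M$ is a ball quotient.
	\item The image is $\CC^n\setminus\{0\}$ in an affine chart, and $M$ is finitely covered by one of the Hopf manifolds of Example~\ref{ex:hopf}.
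\end{enumerate}
\end{theorem}

\noindent
We then come to indefinite metrics defined on all of $M$.

\begin{theorem}\label{thm:complete}
A closed K\"ahler manifold of index one with non-zero constant HSC is geodesically complete. After rescaling the metric, it is a quotient of $X_\kappa$ by a discrete group acting freely and properly.
\end{theorem}

\begin{theorem}\label{thm:existence}
A closed K\"ahler manifold of complex dimension $n$ and index one with constant HSC $c\neq0$ exists if and only if $c<0$ and $n$ is odd.
\end{theorem}

\noindent
Some comments on the scope of these statements and on earlier work are in order.
\begin{itemize}[left=1em]
	\item
	We do not assume that the holonomy is discrete, that the developing map is injective, or that $M$ admits a definite K\"ahler metric.
	\item
	Closed complex surfaces with flat projective structures were classified by Kobayashi--Ochiai and Klingler~\cite{KO,Klingler98}. Projective algebraic manifolds with such structures were classified by Jahnke--Radloff~\cite{JR}. The theorems above are therefore of interest for $n\geq3$.
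	\item
	The closest completeness result known to us is due to Tholozan~\cite{Tholozan}. It concerns \emph{flat} K\"ahler metrics of index one and assumes that the developing map is injective. Under the same assumption, flat metrics of real signature $(2,2)$ are treated in~\cite{DGH}.
	\item
	For $n\leq3$, every K\"ahler metric is, up to sign, definite or of index one. In these dimensions Theorem~\ref{thm:complete} thus covers all signatures.
	\item
	For \emph{complete} manifolds, Theorem~\ref{thm:existence} is known. The sign of $c$ is given by the argument of Calabi--Markus~\cite{CM}, the examples are due to Kobayashi~\cite{Kobayashi}, and the parity of $n$ is a special case of a theorem of Kassel--Morita--Tholozan~\cite{KMT}. What is new is that completeness need not be assumed.
\end{itemize}

\noindent
Section~\ref{sec:estimates} describes how a curve in $X$ can fail to lift to $Y$. Section~\ref{sec:method} develops the method, which is based on lifting round discs. Theorem~\ref{thm:structure} is proved in Section~\ref{sec:structure}, Theorem~\ref{thm:ball} in Section~\ref{sec:ball}, and Theorems~\ref{thm:complete} and~\ref{thm:existence} in Section~\ref{sec:complete}.

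\section{Singular points and their walls}\label{sec:estimates}

Up to the end of Section~\ref{sec:structure}, $M$ and $Y$ are as in Theorem~\ref{thm:structure}. We write $\hX=\{z\in V:Q(z)>0\}$. A curve in $V\setminus\{0\}$ is said to \emph{lift} if its projection to $\CP^n$ lifts through $\dev$. Lifts with a given initial point are unique.

Carri\`ere~\cite{Carriere} observed that small balls in $\tM$ develop to ellipsoids which flatten towards a hyperplane as one leaves $\tM$. For K\"ahler metrics of index one this hyperplane is complex, as was used in~\cite{Tholozan}. We need a differential version of this observation. It must hold although the image of $Y$ in $M$ is not compact in general.

\subsection{A field of negative lines}

The orthogonal splittings of $V$ into a positive and a negative subspace form a contractible space. Hence there is a smooth equivariant family of such splittings $V=V_+(x)\oplus V_-(x)$, for $x\in\tM$. Put $|v|_x^2=Q(v_+)-Q(v_-)$. Since $M$ is closed, there is $\veps_0>0$ such that, for all $x\in\tM$ and $[z]=\dev(x)$,
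\begin{equation}\label{eqn:radius}
	\text{the segment from $z$ to $z+w$ lifts from $x$ whenever }|w|_x\leq\veps_0|z|_x\,.
\end{equation}

Now let $x\in Y$ and $Q(z)=1$. Write
\[
	z=a\cosh d+b\sinh d\,,\qquad z'=a\sinh d+b\cosh d\,,
\]
where $a\in V_+(x)$ and $b\in V_-(x)$ are unit vectors. Put $R=\cosh d$ and $F=\{a,b\}^\perp$. Let $\|\cdot\|_x$ be the Hermitian norm which agrees with $|\cdot|_x$ on $F$, and for which $z,z'$ are orthonormal and orthogonal to $F$. Since $z'-z\tanh d=b/R$, we have
\begin{equation}\label{eqn:norms}
	|v|_x\leq2R\|v\|_x\quad(v\in V)\,,\qquad\qquad \dist_x(v,\CC z)\leq\|v\|_x\quad(v\in z^\perp)\,,
\end{equation}
where $\dist_x$ refers to $|\cdot|_x$.

For $\kappa=1$ put $T=z'$. For $\kappa=-1$ let $T$ be a unit vector in the line $F\cap V_+(x)$. In both cases $T$ is determined by $x$ up to a phase, $T\perp z$, $Q(T)=-\kappa$, and
\begin{equation}\label{eqn:majorant}
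	\|v\|_x^2=\kappa Q(v)+2|\la v,T\ra|^2\qquad(v\in z^\perp)\,.
\end{equation}

\begin{lemma}\label{la:bounded}
There are constants $\veps_1,C_1>0$, independent of $x\in Y$, with the following properties.
\begin{enumerate}[label=(\roman*)]
	\item If $\|w\|_x\leq\veps_1$, the segment from $z$ to $z+w$ lies in $\hX$ and lifts from $x$.
	\item Along a curve in $Y$, with phases chosen such that $\la\dot z,z\ra=\la\dot T,T\ra=0$, we have $\|\dot T\|_x\leq C_1\|\dot z\|_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim~(i) follows from~\eqref{eqn:radius}, \eqref{eqn:norms} and $|z|_x\geq R$.

For~(ii), the $z$-component of $\dot T$ is controlled by $\la\dot T,z\ra=-\la T,\dot z\ra$. It remains to bound $\la\dot T,w\ra$ for $w\in\{z,T\}^\perp$ with $\|w\|_x=1$. Let $z_+$ be the $V_+(x)$-component of $z$. Then
\[
	\CC T=(\CC z_+\oplus V_-(x))\cap z^\perp\quad(\kappa=1)\,,\qquad
	\CC T=V_+(x)\cap z^\perp\quad(\kappa=-1)\,.
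\]
These formulas define a smooth equivariant line field wherever $z_+\neq0$. This includes the set $\dev^{-1}\{Q\geq0\}$, which is compact modulo $\pi_1(M)$. Measured with $|\cdot|_x$, the speed of $[T]$ is therefore at most a constant times the speed of $[z]$. By~\eqref{eqn:norms}, the latter is at most $\|\dot z\|_x/R$. Hence
\[
	|\la\dot T,w\ra|\leq C\,|T|_x\,|w|_x\,\|\dot z\|_x/R\,.
\]
For $\kappa=1$ we have $|T|_x\leq2R$ and $|w|_x=1$. For $\kappa=-1$ we have $|T|_x=1$ and $|w|_x\leq2R$. This proves the claim.
\end{proof}

\subsection{The basic estimate}

Let $|\cdot|$ be the Euclidean norm of $V=\CC^{n+1}$, with standard basis $e_0,\dots,e_n$, and give $\PP(V)$ the Fubini--Study distance. Define
\[
	\delta=\frac1{|T|}\,,\qquad\nu=\frac{T}{|T|}\,,\qquad
	\sigma=(\delta,[\nu]):Y\to(0,1]\times\PP(V)\,.
\]
The map $\sigma$ is smooth, and $Q(\nu)=-\kappa\delta^2$. From now on, representatives $z\in\hX$ need not be normalised.

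\begin{lemma}\label{la:estimate}
For each compact set $K\subset\hX$ there is a constant $C$ such that the following holds at all $x\in Y$ lying over some $z\in K$.
\begin{enumerate}[label=(\roman*)]
	\item Along lifted curves, $|\dot\sigma|\leq C\big(\delta|\dot z|+|\la\dot z,\nu\ra|\big)$.
	\item If $|w|\leq\delta/C$, the segment from $z$ to $z+w$ lies in $\hX$ and lifts from $x$.
	\item There is a null vector $v\in z^\perp$ with $|v|=1$ and $\dist([v],[\nu])\leq C\delta$, such that the segment from $z$ to $z+tv$ lifts from $x$ for all $t\in\CC$ with $|t|\leq1/(C\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalising $z$ only changes the constants. Choose $A\in U(Q)$ with $Ae_0=z$ and $Ae_1=T$. Then $\|v\|_x=|A^{-1}v|$. The stabiliser of $[e_0]$ is $U(1)\times U(1,n-1)$. Its Cartan decomposition gives
\[
	A=A_0\,a_\tau\,k\,,\qquad\tau\geq0\,.
\]
Here $A_0$ lies in a compact set depending only on $K$, the element $a_\tau$ is the hyperbolic rotation by $\tau$ in the plane of $e_1,e_2$, and $k\in U(1)\times U(1)\times U(n-1)$. In particular, $|T|$ is comparable to $e^\tau$.

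The singular values of $a_\tau$ are $e^\tau,1,\dots,1,e^{-\tau}$. Hence $A$, $A^{-1}$ and also $\Lambda^2A$ have norm at most $Ce^\tau$. With the phases of Lemma~\ref{la:bounded}, this gives
\[
	|\dot T|+|T\wedge\dot T|\leq Ce^\tau\|\dot T\|_x\leq Ce^\tau\|\dot z\|_x\,.
\]
The speed of $[\nu]$ is $|T\wedge\dot T|/|T|^2$, and $|\dot\delta|\leq|\dot T|/|T|^2$. Thus $|\dot\sigma|\leq C\delta\|\dot z\|_x$, and~(i) follows from~\eqref{eqn:majorant}.

Claim~(ii) follows from Lemma~\ref{la:bounded}(i), since $\|w\|_x\leq C|w|/\delta$. For~(iii), take $v$ proportional to $A_0(e_1+e_2)$. Then $\|v\|_x\leq C\delta$, while $T$ is proportional to $A_0(e_1\cosh\tau+e_2\sinh\tau)$.
\end{proof}

\begin{lemma}\label{la:wall}~

\noindent(i) Let $z:[0,1]\to\hX$ be a $C^1$ curve with a lift $x:[0,1)\to Y$ that does not extend to $1$. Then $\sigma(x(s))\to(0,[\ell])$ as $s\to1$, where $\ell$ is null and $\la z(1),\ell\ra=0$.

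\noindent(ii) Let $z_j:[0,1]\to\hX$ be curves with lifts $x_j$. Assume that they converge in $C^1$ to a curve in $\hX\cap\ell^\perp$. If $\sigma(x_j(0))\to(0,[\ell])$, then also $\sigma(x_j(1))\to(0,[\ell])$.
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{la:estimate}(i), $\sigma(x(s))$ has bounded speed, so it converges. If $\delta$ had a positive limit, the lift would extend by Lemma~\ref{la:estimate}(ii). The properties of $\ell$ follow from $Q(\nu)=-\kappa\delta^2$ and $\nu\perp z$.

(ii) Let $f_j=\delta+\dist([\nu],[\ell])$ along $x_j$. Since $\la\dot z_j,\ell\ra\to0$ uniformly, Lemma~\ref{la:estimate}(i) gives $\dot f_j\leq C(f_j+\veps_j)$ almost everywhere, with $\veps_j\to0$. The claim follows from Gronwall's inequality.
\end{proof}

\noindent
In the situation of~(i) we call the endpoint \emph{singular}, and we call $\ell$ its \emph{wall}. Part~(ii) says that being singular propagates along $\ell^\perp$.

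\section{Method for Theorem~\ref{thm:structure}}\label{sec:method}

The hyperplanes $\PP(\ell^\perp)$ have real codimension two. Geodesic triangles can therefore be pierced by them, and the convexity arguments of~\cite{Carriere,Klingler96} do not apply. We replace segments by round discs in complex lines. The use of maximal round discs is borrowed from the theory of M\"obius structures, due to Thurston and Kulkarni--Pinkall~\cite{KP}.

Fix $x\in Y$ and $z\in\hX$ with $[z]=\dev(x)$. Let $\DD\subset V$ be the set of all $w$ for which the segment from $z$ to $z+w$ lies in $\hX$ and lifts from $x$. This set is open and star-shaped, and the endpoint of the lift defines a continuous map $E:\DD\to Y$. Put
\[
	N(w)=\inf\{\rho>0:\ tw\in\DD\ \text{ for all $t\in\CC$ with }|t|\leq1/\rho\}\,.
\]
The function $N$ is finite and upper semicontinuous, and $N(cw)=|c|N(w)$. We call $w$ \emph{admissible at radius $r$} if $z+tw\in\hX$ for all $|t|\leq r$.

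A \emph{lifted disc} is an open round disc $D$ in a projective line, with $\bar D\subset X$, together with a continuous section $D\to Y$ of $\dev$. If the section passes through $x$, then $D=\{[z+tw]:|t|<1\}$ for some $w$, and the section is $E(tw)$. By Lemma~\ref{la:estimate}(i), $\sigma$ is Lipschitz on $D$, so it extends to $\bar D$. A boundary point is singular precisely if $\delta$ vanishes there, and the extension of $\sigma$ gives its wall $\ell$. At all other boundary points the section extends to a neighbourhood.

We always have $\la z,\ell\ra\neq0$. Otherwise the radius from $z$ to the singular point would lie in $\ell^\perp$, and Lemma~\ref{la:wall}(ii) would give $\delta(x)=0$. In particular, distinct singular points of a lifted disc have non-proportional walls.

Suppose that $N(w)>0$ and that $w$ is admissible at radius $1/N(w)$. The disc of this radius is then a lifted disc with at least one singular boundary point. We call the walls of these points the \emph{contacts} of $w$, and we normalise them by $\la z,\ell\ra=1$. Each contact satisfies $|\la w,\ell\ra|=N(w)$.

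\subsection{Convexity}

\begin{lemma}\label{la:convex}
Assume that $w_s=(1-s)w_0+sw_1$ is admissible at radius $1$ for all $s\in[0,1]$.
\begin{enumerate}[label=(\roman*)]
	\item If $N(w_0)\leq1$ and $N(w_1)\leq1$, then $N(w_s)\leq1$ for all $s$.
	\item If $N(w_0)=1$, and if $\la w_1,\ell\ra=\la w_0,\ell\ra$ for some contact $\ell$ of $w_0$, then $N(w_1)\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $r\leq1$ be maximal such that $tw_s\in\DD$ for all $|t|<r$ and all $s$. Suppose that $r<1$. As $\DD$ is open, there is $s_0$ with $N(w_{s_0})=1/r$. Let $\ell$ be a contact of $w_{s_0}$. The function $s\mapsto|\la w_s,\ell\ra|$ is convex. Hence it is at least $1/r$ on the whole interval between $s_0$ and one of the endpoints $i\in\{0,1\}$. On this interval, the curves
\begin{equation}\label{eqn:curves}
	s\longmapsto z-\theta\,\frac{w_s}{\la w_s,\ell\ra}\,,\qquad 0<\theta<1\,,
\end{equation}
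are lifted by $E$. As $\theta\to1$ they converge in $C^1$ to a curve in $\hX\cap\ell^\perp$, and at $s=s_0$ they approach the singular point with wall $\ell$. By Lemma~\ref{la:wall}(ii), $\delta$ also tends to zero at $s=i$. Thus $-w_i/\la w_i,\ell\ra\notin\DD$. This contradicts $N(w_i)\leq1$, because $|\la w_i,\ell\ra|>1$.

(ii) Suppose that $N(w_1)<1$. By~(i), the curves~\eqref{eqn:curves} lift on all of $[0,1]$. As before, we obtain $-w_1/\la w_1,\ell\ra\notin\DD$. Since $|\la w_1,\ell\ra|=1$, this is a contradiction.
\end{proof}

\noindent
We note two consequences. Let $\ell$ be a contact of $w$. Apply part~(ii), after scaling, to $w$ and $w'\la w,\ell\ra/\la w',\ell\ra$. Since admissibility is an open condition, we get
\begin{equation}\label{eqn:support}
	N(w')\geq|\la w',\ell\ra|\qquad\text{for all $w'$ near $w$.}
\end{equation}
In particular, $N$ is continuous at $w$.

Next, let $w$ be admissible at radius $1$ with $N(w)\leq1$. Let $v\in z^\perp$ be null with $\Re\la w,v\ra=0$. Then
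\begin{equation}\label{eqn:subadditive}
	N(w+yv)\leq1+yN(v)\qquad(y\geq0)\,.
\end{equation}
Indeed, take $\rho>N(v)$ and put $w_0=w$, $w_1=v/\rho$. Then $Q(z+tw_s)=Q(z+t(1-s)w)$, so part~(i) applies. Use it with $s/(1-s)=y\rho$, and let $\rho\to N(v)$.

\subsection{Orthogonality of walls}

The following proposition is the main step of the paper.

\begin{proposition}\label{prop:orthogonal}
The walls of any two singular boundary points of a lifted disc are orthogonal.
\end{proposition}

\begin{proof}
Let $[p]\neq[q]$ be the two points and $\alpha,\beta$ their walls. Suppose that $\la\alpha,\beta\ra\neq0$. Choose the representatives such that
\[
	D=\{[q+cp]:\Re c>0\}\,,\qquad\la p,\beta\ra=1\,.
\]
For small $\veps>0$ put
\[
	z=p+\veps q\,,\qquad w=-p+\veps q\,,
\]
and let $x$ be the point of the lifted disc over $[z]$. All constants below are independent of $\veps$.

We have $z+tw=(1-t)p+\veps(1+t)q$, so $D$ is the disc $|t|<1$. Thus $N(w)=1$, and $\beta$ is a contact of $w$ with $\la w,\beta\ra=-1$. Moreover $|1-t|+\veps|1+t|\geq2\veps$. Since $\bar D$ is compact in $X$, there is $c_1>0$ with
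\begin{equation}\label{eqn:margin}
	Q(z+tw)\geq c_1\veps^2\qquad(|t|\leq1)\,.
\end{equation}

Since $\sigma$ is Lipschitz on $D$, the value $\sigma(x)$ is within $O(\veps)$ of $(0,[\alpha])$. By Lemma~\ref{la:estimate}(iii), there is a null vector $v\in z^\perp$ with
\[
	|v|=1\,,\qquad N(v)=O(\veps)\,,\qquad|\la v,\beta\ra|\geq c_2>0\,.
\]
Multiplying $v$ by a phase, we arrange that $\Re\la w,v\ra=0$. Changing its sign if necessary, we also arrange that $\Re\la v,\beta\ra\leq0$. Note that $\la w,v\ra=\la w+z,v\ra=2\veps\la q,v\ra=O(\veps)$. Now put
\[
	y=\veps^{2/3}\,,\qquad m=1-y\la v,\beta\ra\,,\qquad w_0=w\,,\qquad w_1=\frac{w+yv}{m}\,.
\]
Then $\la w_1,\beta\ra=\la w_0,\beta\ra$ and $|m|^2\geq1+c_2^2y^2$. For small $\veps$, inequality~\eqref{eqn:subadditive} yields
\begin{equation}\label{eqn:gain}
	N(w_1)\leq\frac{1+O(\veps^{5/3})}{\sqrt{1+c_2^2\,\veps^{4/3}}}<1\,.
\end{equation}

On the other hand, $w_s=\mu w+(sy/m)v$ with $\mu=1-s+s/m$. Here $|\mu|\leq1$ and $\mu/\bar m=1+O(y)$. As $v$ is null and orthogonal to $z$,
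\[
	Q(z+tw_s)=Q(z+t\mu w)+2|t|^2sy\,\Re\Big(\frac{\mu}{\bar m}\la w,v\ra\Big)\,.
\]
The number $\la w,v\ra$ is purely imaginary, so the last term is $O(y^2\veps)=O(\veps^{7/3})$. By~\eqref{eqn:margin}, all $w_s$ are admissible at radius $1$ when $\veps$ is small. Lemma~\ref{la:convex}(ii) now gives $N(w_1)\geq1$, contrary to~\eqref{eqn:gain}.
\end{proof}

\section{Proof of Theorem~\ref{thm:structure}}\label{sec:structure}

We apply the method to the projective lines contained in $X$, which we call \emph{compact lines}. They correspond to the positive definite planes in $V$. Every point of $X$ lies on a compact line, and being joined by a compact line is an open condition on pairs of distinct points.

With $x$ and $z$ as before, let $w^\circ$ be the component of $w$ orthogonal to $z$. We call $w$ \emph{compact} if $Q(w^\circ)>0$, that is, if $z$ and $w$ span a compact line. Compact vectors are admissible at every radius, and so are null vectors in $z^\perp$. A \emph{contact at $x$} is a contact of some compact vector.

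\subsection{Slices}

A \emph{slice} is a connected component $\Sigma\subset Y$ of $\dev^{-1}(\Lambda)$, where $\Lambda$ is a compact line. It is of \emph{type 0} if it is mapped bijectively onto $\Lambda$. It is of \emph{type 1} if it is mapped bijectively onto the complement of a point of $\Lambda$. Otherwise it is of \emph{type 2}.

\begin{lemma}\label{la:slices}
Let $\Sigma$ be a slice through $x$. If it is of type 0 or 1, there is a compact vector $v$ with $[v]\in\Lambda$ and $N(v)=0$. If it is of type 2, it contains a lifted disc through $x$ with two singular boundary points.
\end{lemma}

\begin{proof}
Write $\Lambda=\{[v+cz]:c\in\CC\}\cup\{[z]\}$, and put $\rho(c_0)=N(v+c_0z)$. This is the smallest number such that the disc $\{|c-c_0|>\rho(c_0)\}\cup\{\infty\}$ lifts through $x$. The function $\rho$ is $1$-Lipschitz. It has a zero if and only if $\Sigma$ is of type 0 or~1.

Assume that it has no zero. A singular point $c_*$ of one of these discs cannot lie in another one, since two round discs have connected intersection and the sections agree on it. Hence $\rho(c)\geq|c-c_*|$, and $\rho$ attains its minimum at some $c_0$.

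Suppose that the corresponding disc has only one singular point $c_1$. Then its section extends across all other boundary points. For small $\veps>0$ it therefore extends to the exterior of the circle with centre $c_0+\veps(c_1-c_0)$ and radius $(1-\veps/2)\rho(c_0)$. This contradicts minimality.
\end{proof}

Call $O\subset Y$ a \emph{small ball} if it is mapped bijectively onto a round ball in an affine chart. Two points of a small ball whose images are joined by a compact line lie in a common slice. Given $x\in O$, choose $x_1\neq x$ in $O$ on a slice through $x$. Then every point near $x$ shares a slice with $x_1$. Since $Y$ is connected, we conclude:
\begin{equation}\label{eqn:chain}
	\text{a function on $Y$ that is constant on every slice is constant.}
\end{equation}

\subsection{The zeros of $N$}

Let $Z(x)$ be the set of those $v\neq0$ with $N(v)=0$ which are either compact, or null and orthogonal to $z$.

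\begin{lemma}\label{la:annihilate}
Every contact at $x$ is orthogonal to every $v\in Z(x)$.
\end{lemma}

\begin{proof}
Let $\ell$ be a contact of the compact vector $w$, with $N(w)=1$. Multiply $v$ by a phase such that $\Re\la w^\circ,v^\circ\ra=0$. Then $w+yv$ is compact for all real $y$. Lemma~\ref{la:convex}(i) therefore applies to $w_0=w$ and $w_1=\lambda v$, for every real $\lambda$. Letting $\lambda\to\pm\infty$, we obtain $N(w+yv)\leq1$ for all real $y$. By~\eqref{eqn:support},
\[
	|\la w,\ell\ra+y\la v,\ell\ra|\leq1=|\la w,\ell\ra|
\]
for small $y$ of both signs. This forces $\la v,\ell\ra=0$.
\end{proof}

\begin{lemma}\label{la:zero}
The set $Z(x)\cap z^\perp$ is not empty.
\end{lemma}

\begin{proof}
Suppose that $N>0$ on the non-zero vectors of the cone $\{v\in z^\perp:Q(v)\geq0\}$. By~\eqref{eqn:support}, $N$ is continuous there, so $N(v)\geq c|v|$ for some $c>0$. Hence $N$ attains a minimum on $\{v\in z^\perp:Q(v)=1\}$, say at $v$.

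By Proposition~\ref{prop:orthogonal}, the contacts of $v$ span a totally isotropic subspace $P$. It contains no vector of the form $v+c'z$, so $v\notin P+\CC z$. Thus there is $u\in z^\perp\cap P^\perp$ with $\la u,v\ra=1$. Put $v_\veps=v+\veps u$. Then $Q(v_\veps)=1+2\veps+O(\veps^2)$, and minimality gives
\begin{equation}\label{eqn:increase}
	N(v_\veps)\geq N(v)\big(1+\veps+O(\veps^2)\big)\,.
\end{equation}

Let $\ell_\veps$ be a contact of $v_\veps$, belonging to the singular point $z+t_\veps v_\veps$. Along a sequence $\veps\downarrow0$ we have $[\ell_\veps]\to[\ell]$ and $t_\veps\to t$, where $|t|=1/N(v)$. By Lemma~\ref{la:estimate}(i), for $0<\theta<1$ the value $\sigma(E(\theta t_\veps v_\veps))$ is within $C(1-\theta)$ of $(0,[\ell_\veps])$. Let first $\veps\to0$ and then $\theta\to1$. We see that $\ell$ is a contact of $v$. The normalised contacts thus converge, and $\la u,\ell_\veps\ra\to\la u,\ell\ra=0$.

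The vectors $v_\veps$ and $v\la v_\veps,\ell_\veps\ra/\la v,\ell_\veps\ra$ both tend to $v$, so the segment between them consists of compact vectors. Lemma~\ref{la:convex}(ii), after scaling, gives
\[
	N(v)\geq|\la v,\ell_\veps\ra|\geq N(v_\veps)-\veps|\la u,\ell_\veps\ra|=N(v_\veps)-o(\veps)\,.
\]
This contradicts~\eqref{eqn:increase}.
\end{proof}

\begin{lemma}\label{la:type}
All slices are of the same type. Type 2 occurs only if $\kappa=-1$ and $n\geq3$.
\end{lemma}

\begin{proof}
Suppose that a slice through $x$ is of type~2. By Lemma~\ref{la:slices} and Proposition~\ref{prop:orthogonal}, two contacts at $x$ span a totally isotropic plane $\Pi$. Such a plane exists only if $\kappa=-1$ and $n\geq3$. In that case $Q$ is negative semidefinite on $\Pi^\perp$, with kernel $\Pi$. By Lemma~\ref{la:annihilate} we have $Z(x)\subset\Pi^\perp$, so $Z(x)$ contains no compact vector. By Lemma~\ref{la:slices}, all slices through $x$ are of type~2.

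Suppose next that a slice through $x$ is of type~0. It is compact, so the slices through $x$ over nearby lines are also of type~0. Hence $Z(x)$ spans $V$, and by Lemma~\ref{la:annihilate} there are no contacts at $x$. All slices through $x$ are then of type~0.

The type is thus a function of the point. The claim follows from~\eqref{eqn:chain}.
\end{proof}

\subsection{Finalising the proof of Theorem~\ref{thm:structure}}

\subsubsection{Types 0 and 1}

In type~0 put $X'=X$.

In type~1, each compact line $\Lambda$ through $\dev(x)$ has one point $p(\Lambda)$ that is missed by the slice through $x$. It is represented by a vector in $Z(x)$, and it is a singular point of lifted discs through $x$. The lines $\Lambda$ form an open set of lines through $\dev(x)$, so the points $p(\Lambda)$ span at least a hyperplane. By Lemma~\ref{la:annihilate}, all contacts at $x$ are therefore equal to a single vector $\ell(x)$, and $p(\Lambda)=\Lambda\cap\PP(\ell(x)^\perp)$.

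Any two points of a slice lie in a common lifted disc with $p(\Lambda)$ on its boundary. Hence $[\ell(x)]$ is constant on slices, and by~\eqref{eqn:chain} it is a constant $[\ell]$. Put $X'=X\setminus\PP(\ell^\perp)$. Since $\la z,\ell(x)\ra\neq0$, we have $\dev(Y)\subset X'$.

In both types, every slice over $\Lambda$ is mapped bijectively onto $\Lambda\cap X'$. Given $y\in X'$, choose a point $y_0\neq y$ of $X'$ on a compact line through $y$. The points $y'$ near $y$ can be joined to $y_0$ by paths in $X'$ which lie in compact lines and depend continuously on $y'$. These paths lift from any point of $Y$ over either end. So $\dev:Y\to X'$ is a covering.

The space $X$ is simply connected. So is $X\setminus\PP(\ell^\perp)$: in suitable affine coordinates it is given by $\Re\zeta_1>q(\zeta_2,\dots,\zeta_n)$, for a Hermitian form $q$. We thus obtain the cases~(i) and~(ii) of the theorem.

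\subsubsection{Type 2}

Let $D$ be a lifted disc in a slice, with two singular boundary points whose walls span the plane $\Pi$. Let $x$ be any point of $D$. By Lemma~\ref{la:annihilate}, a vector $v\in Z(x)\cap z^\perp$ lies in $\Pi^\perp$. As $Q(v)\geq0$, it lies in $\Pi$. Together with Lemma~\ref{la:zero}, this shows that $Z(x)\cap z^\perp$ spans the null line
\begin{equation}\label{eqn:xi}
	\xi(x)=\Pi\cap z^\perp\,.
\end{equation}
The set $Z(x)$ does not depend on $D$, and every point of $Y$ lies in such a disc. We have thus defined a map $\xi:Y\to\PP(V)$. It is equivariant under the stabiliser of $Y$.

The map~\eqref{eqn:xi} is injective on $D$, since the orthogonal complement of a positive plane is negative definite. So $\Pi$ is spanned by the values of $\xi$ on any non-empty open subset of $D$. By Lemma~\ref{la:slices}, every slice $\Sigma$ is covered by such discs. As $\Sigma$ is connected, $\xi$ maps it into a single totally isotropic plane $\Pi(\Sigma)$. In particular, $\xi(x)\perp\xi(x')$ whenever $x$ and $x'$ share a slice.

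Let $x\in\Sigma$. Choose two further points $x_1,x_2\in\Sigma$ in a small ball around $x$, such that $\xi(x_1)$ and $\xi(x_2)$ span $\Pi(\Sigma)$. Every point $x'$ near $x$ shares a slice with $x_1$ and a slice with $x_2$. Thus $\xi(x')$ is null and orthogonal to $\Pi(\Sigma)$, which means that it lies in $\Pi(\Sigma)$. It follows that all slices through $x$ have the same plane. By~\eqref{eqn:chain}, all slices in $Y$ have the same plane. This plane is invariant under the stabiliser of $Y$, which is case~(iii).

Theorem~\ref{thm:structure} is proved.

\section{Proof of Theorem~\ref{thm:ball} (holonomy in $PU(n,1)$)}\label{sec:ball}

We start with two lemmas that are also needed in Section~\ref{sec:complete}. The first is a characteristic class argument in the tradition of~\cite{KOno,BL}. The second is the argument of Calabi--Markus~\cite{CM}.

\begin{lemma}\label{la:chern}
Let $\kappa=\pm1$. If $\dev(\tM)\subset X$ in Theorem~\ref{thm:structure}, then case~(i) holds.
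\end{lemma}

\begin{proof}
Here $Y=\tM$. In the cases~(ii) and~(iii), the holonomy preserves a totally isotropic subspace $\Pi$ of dimension $d\in\{1,2\}$, and $\dev(\tM)$ does not meet $\PP(\Pi^\perp)$. For $d=2$ this holds because $Q\leq0$ on $\Pi^\perp$.

The preimage of the holonomy group in $SU(Q)$ is finitely generated. By Selberg's lemma it has a torsion-free subgroup of finite index. After passing to a finite cover of $M$, the holonomy therefore lifts to $SU(Q)$.

The tautological line bundle then descends to a line bundle $L$ on $M$, and $L$ embeds into the flat bundle of rank $d$ with fibre $V/\Pi^\perp$. The real Chern classes of a flat bundle vanish. The quotient bundle thus has rank $d-1$ and total Chern class $(1+c_1(L))^{-1}$, so $c_1(L)^d=0$.

But the curvature of the metric $Q$ on $L$ is a non-zero constant multiple of the K\"ahler form $\omega$, and $\omega^n$ is a volume form on the closed manifold $M$. Hence $c_1(L)^n\neq0$. This is a contradiction, as $d\leq2\leq n$.
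\end{proof}

\begin{lemma}\label{la:CM}
For $\kappa=1$, every subgroup of $PU(Q)$ that acts properly discontinuously on $X$ is finite.
\end{lemma}

\begin{proof}
The hyperplane $\{z_1=0\}$ is a compact subset of $X$. Since $n\geq2$, it meets each of its translates.
\end{proof}

Now let $\kappa=1$, let $S=\partial B$, and let $M$ be as in Theorem~\ref{thm:ball}.

\subsection{The components over the ball}

The proof of Lemma~\ref{la:bounded}(i) applies equally to points with $Q(z)=-1$, with the roles of $a$ and $b$ exchanged. It shows that every point of $\dev^{-1}(B)$ is the centre of a lifted complex hyperbolic ball of fixed radius. Each component of $\dev^{-1}(B)$ is therefore complete for the complex hyperbolic metric, and it is mapped biholomorphically onto $B$.

Suppose that $\dev^{-1}(S)$ is empty. If $\dev(\tM)\subset B$, we obtain case~(ii) of the theorem. The alternative $\dev(\tM)\subset X$ is impossible by Lemmas~\ref{la:chern} and~\ref{la:CM}, since $X$ is not compact. From now on, we assume that $\dev^{-1}(S)$ is not empty.

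\subsection{The components over the exterior}

Let $Y$ be a component of $\dev^{-1}(X)$. By Theorem~\ref{thm:structure}, it is mapped bijectively onto $X'=X$ or onto $X'=X\setminus\PP(\ell^\perp)$.

The closure $\bar Y$ is a manifold with non-empty boundary. Near each boundary point, $Y$ is one side of the hypersurface $\dev^{-1}(S)$. It follows that $\dev$ is injective on $\bar Y$. It maps $\bar Y$ homeomorphically onto $X'\cup\Omega$, where $\Omega\subset S$ is open and non-empty. If $X'\neq X$, then $[\ell]\notin\Omega$, since $\PP(\ell^\perp)$ meets $X$ arbitrarily close to $[\ell]$. In the same way, $\dev$ is injective on the closure of each component of $\dev^{-1}(B)$.

The stabiliser of $Y$ acts freely and properly on $\bar Y$. The quotient is a closed subset of $M$, so it is compact. The holonomy thus identifies this stabiliser with a discrete group $\Gamma\subset PU(n,1)$ acting freely, properly and cocompactly on $X'\cup\Omega$.

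\subsection{Finalising the proof of Theorem~\ref{thm:ball}}~

\noindent\textbf{Case $X'=X$.}
By Lemma~\ref{la:CM}, $\Gamma$ is finite. So $X\cup\Omega$ is compact, and $\Omega=S$. The component of $\dev^{-1}(B)$ on the other side of $\partial Y$ closes up $\bar Y$ to a copy of $\CP^n$. Hence $\tM=\CP^n$. Every automorphism of $\CP^n$ has a fixed point, and so $M=\CP^n$.
\smallskip

\noindent\textbf{Case $X'=X\setminus\PP(\ell^\perp)$.}
The group $\Gamma$ fixes $[\ell]$. The function $Q(z)/|\la z,\ell\ra|^2$ is continuous and unbounded on $X'\cup\Omega$, so it is not $\Gamma$-invariant. Thus some $\gamma\in\Gamma$ multiplies $\ell$ by a number of modulus different from $1$. This element is loxodromic. Let $[\ell']\in S$ be its second fixed point.

Every $\gamma'\in\Gamma$ fixes $[\ell']$. Otherwise the conjugates $\gamma^k\gamma'\gamma^{-k}$ would be pairwise distinct and bounded for $k\to\infty$ or for $k\to-\infty$, contrary to discreteness. The stabiliser of the two points is the product of $\RR$ and a compact group. So $\la\gamma\ra$ has finite index in $\Gamma$, and $\Gamma$ acts properly on $S^\circ=S\setminus\{[\ell],[\ell']\}$.

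Since $\Gamma$ acts freely on $\Omega$, we have $\Omega\subset S^\circ$. The quotient $\Gamma\backslash\Omega$ is compact, so $\Omega$ is both open and closed in $S^\circ$. The set $S^\circ$ is connected because $n\geq2$. Hence $\Omega=S^\circ$.

Let $Y'$ be the component of $\dev^{-1}(B)$ on the other side of the connected hypersurface $\partial Y$. The stabiliser of $Y$ preserves $Y'$ and acts freely on its closure. So $\dev(\partial Y')$ contains neither $[\ell]$ nor $[\ell']$, and therefore $\partial Y'=\partial Y$. The set $Y\cup\partial Y\cup Y'$ is then open and closed in $\tM$. Thus $\dev$ maps $\tM$ bijectively onto
\[
	X'\cup S^\circ\cup B=\CP^n\setminus\big(\PP(\ell^\perp)\cup\{[\ell']\}\big)\,,
\]
and $\pi_1(M)=\Gamma$. This is case~(iii), and Theorem~\ref{thm:ball} is proved.

\section{Proof of Theorems~\ref{thm:complete} and~\ref{thm:existence} (index one)}\label{sec:complete}

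\subsection{Completeness}

Rescale the metric such that its HSC is $4\kappa$. By Fact~\ref{fct:model}, $M$ satisfies the hypothesis of Lemma~\ref{la:chern}. Hence $\dev:\tM\to X$ is an isometry. This proves Theorem~\ref{thm:complete}.

\subsection{Existence}

By Theorem~\ref{thm:complete} it suffices to consider compact quotients $M=\Gamma\backslash X$. For completeness we include short proofs of the known results on them. For $\kappa=1$ there are none, by Lemma~\ref{la:CM}. So let $\kappa=-1$.
\smallskip

\noindent\textbf{Odd $n$.}
Write $n=2k+1$. The form $Q$ has signature $(2,2k)$, so it comes from a quaternionic Hermitian form of signature $(1,k)$. The group $Sp(1,k)$ acts transitively on $X$, with compact stabiliser $U(1)\times Sp(k)$. It has torsion-free cocompact lattices~\cite{Borel}, and each of them gives a closed quotient of $X$.
\smallskip

\noindent\textbf{Necessity of odd $n$.}
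After passing to a finite cover, we may assume that $\Gamma\subset SU(Q)$ is discrete and torsion-free. Let $\mathcal Z$ be the space of positive planes in $V$, on which $\Gamma$ acts freely and properly, and put $W=\Gamma\backslash\mathcal Z$. The positive planes containing a given point of $X$ form a contractible space. Hence $M$ is homotopy equivalent to the projectivisation of the tautological plane bundle over $W$.

We use cohomology with coefficients in $\mathbb Z/2$. Let $a$ be the reduction of $c_1(L)$, with $L$ as in Lemma~\ref{la:chern}. The Leray--Hirsch theorem gives
\[
	H^*(M)=H^*(W)\oplus a\,H^*(W)\,.
\]
Therefore $H^j(W)=0$ for $j>2n-2$, and there is $u\in H^{2n-2}(W)$ with $au\neq0$. From $TM=\operatorname{Hom}(L,V/L)$ we get $w_2(M)=(n+1)a$. As $M$ is orientable, Wu's formula gives
\[
	(n+1)\,au=\operatorname{Sq}^2u\in H^{2n}(W)=0\,.
\]
So $n$ is odd. This completes the proof of Theorem~\ref{thm:existence}.

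\section{Final remarks}

We have determined all closed flat c-projective manifolds with holonomy in $PU(n,1)$ for $n\geq2$. We have also shown that the closed K\"ahler manifolds of index one and non-zero constant HSC are quotients of their model. Both results rest on Proposition~\ref{prop:orthogonal}, which uses a complex direction transverse to the disc. This direction is missing for $n=1$, where grafting occurs.

For holonomy in $PU(2,n-1)$, Theorem~\ref{thm:structure} describes the part of the manifold that lies over $X$. For $n=3$ it applies to both $Q$ and $-Q$, and hence to both sides of the hypersurface $\{Q=0\}$. We have not determined how the pieces can be assembled.

The restriction to index one is used in Lemma~\ref{la:estimate}, where only one singular value of $a_\tau$ is large. In higher index the singular sets may have higher codimension, so that discs can avoid them. Our arguments do not cover that case.

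\end{document}
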